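\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bdelta}{\overline{\delta}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title[A Hasse bound for points of degree $d$]{A Hasse Bound for Curves with Infinitely Many Points of Degree $d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a curve over a number field, with good reduction at a prime of norm $q$. We show that if $C$ has infinitely many points of degree $d$ over some number field, then $\#C(\F_q)\le d(\sqrt q+1)^2$. This is the bound satisfied by a degree $d$ cover of an elliptic curve, although $C$ need not be such a cover. We deduce that a modular curve of index $\mu$, whose level is not divisible by $30$, has only finitely many points of degree less than $\mu/108$ over every number field. The constant $108$ is best possible. For infinitely many of the curves $X(N)$ and $X_1(N)$ we determine exactly the least degree in which they acquire infinitely many points over some number field.
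\end{abstract}

\maketitle

\section{Introduction}

All curves in this paper are smooth, projective and geometrically connected. The \textbf{gonality} $\gon(C)$ of a curve $C$ will always be taken over an algebraic closure: it is the least degree of a non-constant rational function there.

Let $C$ be a curve over a number field $k$. A \textbf{degree $d$ point over $k$} is a point $P\in C(\overline{k})$ with $[k(P):k]=d$. We write $\delta(C/k)$ for the least $d$ such that there are infinitely many degree $d$ points over $k$. This is the \textbf{minimum density degree} of $C$, also known as its arithmetic degree of irrationality (see \cite{SmithVogt}, \cite{VirayVogt}). We write $\bdelta(C)$ for the minimum of $\delta(C/k')$ over all finite extensions $k'/k$. It depends only on $C_{\overline{k}}$.

A curve of degree $d$ over $\PP^1$, or over an elliptic curve, satisfies $\bdelta(C)\le d$. The converse holds for $d=2$ by Harris and Silverman \cite{HS}, and for $d=3$ by Abramovich and Harris \cite{AH}, who conjectured it in general. Debarre and Fahlaoui \cite{DF} showed that the conjecture is false. Kadets and Vogt \cite{KV} give a substitute for it when the genus is at least of the order of $d^2$. For curves of smaller genus, the general tool has been the inequality
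\begin{equation}\label{eqn:Frey}
\gon(C)\;\le\;2\,\bdelta(C)
\end{equation}
of Abramovich--Harris \cite{AH} and Frey \cite{Frey}, in which the factor $2$ cannot be lowered \cite{SmithVogt}.

In practice \eqref{eqn:Frey} is often combined with Ogg's method \cite{Ogg} of counting points over a finite field. If $C$ has infinitely many degree $d$ points over $k$, then it has a function of degree at most $2d$ defined over $k$, and so
\begin{equation}\label{eqn:FreyOgg}
\#C(\F_q)\;\le\;2d(q+1)
\end{equation}
at any prime of good reduction with norm $q$. A degree $d$ cover of an elliptic curve over $k$ obeys the better bound $d(\sqrt q+1)^2$, by Hasse's theorem. Our first result is that the better bound is always valid, despite the failure of the Abramovich--Harris conjecture. It also does not depend on the field over which the points are found.

\begin{thm}\label{thm:main}
Let $C$ be a curve over a number field $k$ with good reduction at a prime $\mathfrak p$, and let $\F_q$ be a finite extension of the residue field at $\mathfrak p$. Suppose $C$ has infinitely many degree $d$ points over some finite extension of $k$. Then
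\[
\#C(\F_q)\;\le\; d\,(\sqrt q+1)^2 .
\]
If equality holds, then $C_{\overline{k}}$ is a degree $d$ cover of an elliptic curve.
\end{thm}

Information about the Jacobian brings the bound closer to the value $d(q+1)$ expected of a cover of $\PP^1$.

\begin{thm}\label{thm:dim}
Let $C$, $k$, $\mathfrak p$, $q$ be as in Theorem~\ref{thm:main}, and let $J$ be the Jacobian of $C$. Let $a\ge 1$ be an integer such that
\begin{equation}\label{eqn:conda}
\text{$A(k)$ is finite for all abelian subvarieties $A/k$ of $J$ with $\dim A<a$.}
\end{equation}
If $C$ has infinitely many degree $d$ points over $k$, then
\[
\#C(\F_q)\;\le\; d\left(q+1+\frac{2\sqrt q}{a}\right).
\]
\end{thm}
Condition \eqref{eqn:conda} is empty when $a=1$.

Our main application is to modular curves. For a congruence subgroup $\Gamma$ of $\SL_2(\Z)$, let $X_\Gamma/\overline{\Q}$ be the associated curve, and call $\mu(\Gamma)=[\SL_2(\Z):\pm\Gamma]$ its \textbf{index}. The standard lower bound for $\bdelta(X_\Gamma)$ comes from \eqref{eqn:Frey}, Abramovich's gonality bound \cite{Abramovich}, and the eigenvalue estimate of Kim and Sarnak \cite[Appendix 2]{Kim}.

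\begin{thm}[Abramovich, Frey, Kim--Sarnak]\label{thm:old}
For every congruence subgroup $\Gamma$,
\[
\bdelta(X_\Gamma)\;\ge\;\frac{325}{2^{16}}\,\mu(\Gamma)\;=\;\frac{\mu(\Gamma)}{201.6\ldots}\,.
\]
\end{thm}

For $X_0(N)$ over $\Q$ with $6\nmid N$, inequality \eqref{eqn:FreyOgg} and Ogg's count of supersingular points give the denominator $120$. We obtain the optimal denominator, for all $\Gamma$ of level not divisible by $30$.

\begin{thm}\label{thm:modular}
Let $\Gamma$ be a congruence subgroup of level $N$, and let $p$ be a prime not dividing $N$. Then
\[
\bdelta(X_\Gamma)\;\ge\;\frac{p-1}{12(p+1)^2}\,\mu(\Gamma).
\]
In particular:
\begin{enumerate}[(I)]
\item if $30\nmid N$, then $\bdelta(X_\Gamma)\ge\mu(\Gamma)/108$;
\item if $3\nmid N$, then $\bdelta(X_\Gamma)\ge\mu(\Gamma)/96$.
\end{enumerate}
More generally, if $C$ is a model of $X_\Gamma$ over a number field $k$ and $a$ satisfies \eqref{eqn:conda}, then
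\begin{equation}\label{eqn:moddim}
\delta(C/k)\;\ge\;\frac{p-1}{12(p^2+1+2p/a)}\,\mu(\Gamma).
\end{equation}
\end{thm}

Both (I) and (II) are equalities infinitely often. For $m\mid N$ and $N\ge 4$, let $X_1(m,N)$ be the curve attached to
\[
\Gamma_1(m,N)=\left\{\begin{pmatrix}\alpha&\beta\\ \gamma&\epsilon\end{pmatrix}\in\SL_2(\Z)\;:\;
\alpha\equiv\epsilon\equiv1 \!\!\pmod N,\quad N\mid\gamma,\quad m\mid\beta\right\}.
\]
Thus $X_1(1,N)=X_1(N)$ and $X_1(N,N)=X(N)$. The index is
\[
\mu(m,N)\;=\;\frac{mN^2}{2}\prod_{\ell\mid N}\left(1-\frac1{\ell^2}\right),
\]
where $\ell$ runs over primes.

\begin{thm}\label{thm:exact}
Let $m\mid N$.
\begin{enumerate}[(a)]
\item If $9\mid N$, $27\mid mN$ and $10\nmid N$, then $\bdelta(X_1(m,N))=\mu(m,N)/108$.
\item If $8\mid N$, $32\mid mN$ and $3\nmid N$, then $\bdelta(X_1(m,N))=\mu(m,N)/96$.
\end{enumerate}
\end{thm}

The question of which $X_1(m,N)$ have infinitely many degree $d$ points has been studied one small value of $d$ at a time; see for example \cite{DvH}, \cite{DS}, \cite{NV}, which work over $\Q$. We do not know of an earlier determination of $\bdelta$ for infinitely many of these curves.

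To express these results in terms of elliptic curves, say that a finite abelian group $G$ \textbf{potentially occurs infinitely often in degree $d$} if there is a number field $k$ with the following property: infinitely many $j$-invariants arise from elliptic curves $E/K$ such that $[K:k]\le d$ and $G$ embeds in $E(K)$.

\begin{cor}\label{cor:torsion}
Let $G=\Z/m\Z\times\Z/N\Z$ with $m\mid N$.
\begin{enumerate}[(i)]
\item If $G$ is a $2$-group of order at least $32$, it potentially occurs infinitely often in degree $d$ if and only if $mN^2\le 256d$.
\item If $G$ is a $3$-group of order at least $27$, it potentially occurs infinitely often in degree $d$ if and only if $mN^2\le 243d$.
\item If $G$ has prime order $N$ and potentially occurs infinitely often in degree $d$, then $N^2\le192d+1$.
\end{enumerate}
\end{cor}

The proof of Theorem~\ref{thm:main} adapts Weil's proof of the Riemann hypothesis for curves \cite{Weil}. By a theorem of Faltings, it is enough to treat a family of degree $d$ divisors parametrized by an abelian variety $A$. After reduction modulo $\mathfrak p$, the family is a divisor $Z$ on $C\times A$. We intersect $Z$ with its pullback by the Frobenius of $C$ alone. Each point of $C(\F_q)$ contributes to the intersection, and the Castelnuovo--Severi inequality bounds the total. The bound is strong enough because translations of $A$ move $Z$.

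Section~\ref{sec:prelim} collects the results we quote and deals with pencils. Section~\ref{sec:key} contains the intersection argument, and Section~\ref{sec:proofs} deduces Theorems~\ref{thm:main} and~\ref{thm:dim} from it. The results on modular curves are proved in Section~\ref{sec:modular}, and Section~\ref{sec:examples} gives numerical illustrations.

\section{Pencils and abelian varieties in $W_d$}\label{sec:prelim}

Let $C^{(d)}$ be the $d$-th symmetric power of a curve $C$. It represents relative effective divisors of degree $d$, and the same is true for a smooth projective family of curves \cite[Section 9.3]{BLR}. The Abel map $C^{(d)}\to\Pic^d(C)$ sends a divisor to its class. Its non-empty geometric fibres are, as schemes, the projective spaces $\lvert D\rvert$. We denote its image by $W_d(C)$. We need the following theorem \cite{Faltings}.

\begin{thm}[Faltings]\label{thm:Faltings}
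Let $W$ be a closed subvariety of an abelian variety over a number field $k$. Then $W(k)$ is a finite union of sets $x+A(k)$, where $x\in W(k)$, and $A$ is an abelian subvariety over $k$ with $x+A\subseteq W$.
\end{thm}

The next lemma is standard; compare \cite{AH} and \cite{Frey}.

\begin{lem}\label{lem:dichotomy}
Let $C$ be a curve over a number field $k$ with infinitely many degree $d$ points over $k$, and let $a$ satisfy \eqref{eqn:conda}. Then either $\gon(C)\le d$, or $W_d(C)$ contains a translate of an abelian subvariety of dimension at least $a$.
\end{lem}
\begin{proof}
The Galois orbits of the degree $d$ points give infinitely many elements of $C^{(d)}(k)$. Any one of them identifies $\Pic^d(C)$ with the Jacobian over $k$. If $\gon(C)>d$, then no two of them are linearly equivalent, so $W_d(C)(k)$ is infinite. Theorem~\ref{thm:Faltings} then gives a translate $x+A\subseteq W_d(C)$ with $A(k)$ infinite, and $\dim A\ge a$ by \eqref{eqn:conda}.
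\end{proof}

We shall count fixed points of an arbitrary self-map of degree at least $2$, since in Section~\ref{sec:modular} we use a twist of Frobenius. For such a map $F$ of a curve over an algebraically closed field, let $n(F)$ be the number of its fixed points, counted without multiplicity. This number is finite. The following lemma is Ogg's argument \cite{Ogg}, phrased so that no field of definition is involved.

\begin{lem}\label{lem:pencil}
Let $X$ be a curve over an algebraically closed field, and let $F:X\to X$ have degree $q\ge2$. Then $n(F)\le(q+1)\gon(X)$.
\end{lem}
\begin{proof}
Let $f$ be a function of degree $\gon(X)$. After a change of coordinate on $\PP^1$, no fixed point of $F$ is a pole of $f$. The function $f\circ F-f$ is non-zero, because its two terms have different degrees. It has at most $(q+1)\gon(X)$ poles, counted with multiplicity, and it vanishes at every fixed point.
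\end{proof}

Finally, we state the form of the Castelnuovo--Severi inequality that we use; see \cite{MT} or \cite[Exercise V.1.9]{Hartshorne}.

\begin{thm}[Castelnuovo--Severi]\label{thm:CS}
Let $X$, $B$ be curves over an algebraically closed field. Let $D$ be any divisor on $X\times B$, and let $d_1$, $d_2$ be its degrees on the fibres of the two projections. Then $D^2\le 2d_1d_2$.
\end{thm}

\section{Fixed points and families of divisors}\label{sec:key}

In this section the ground field is algebraically closed, of any characteristic. Our aim is the following proposition.

\begin{prop}\label{prop:key}
Let $X$ be a curve with $\gon(X)>d$, and let $F:X\to X$ have degree $q\ge2$. Let $A$ be an abelian variety of dimension $b\ge1$, let $u:A\to X^{(d)}$ be a finite morphism, and let $Z\subset X\times A$ be the corresponding relative effective divisor. Then
\[
n(F)\;\le\;d\left(q+1+\frac{2\sqrt q}{b}\right).
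\]
If $n(F)=d(\sqrt q+1)^2$, then $b=1$, the divisor $Z$ is prime, and $Z^2=0$.
\end{prop}

We first reduce to the case where $Z$ is prime, by the argument that proves \eqref{eqn:Frey}.

\begin{lem}\label{lem:prime}
Exactly one component of $Z$ dominates $X$, and it has multiplicity $1$. The other components have the form $\{P\}\times A$.
\end{lem}
\begin{proof}
A component that does not dominate $X$ has the form $\{P\}\times A$. As $u$ is non-constant, some component $Z_1$ dominates $X$. Since $Z_1$ is a Cartier divisor containing no fibre $X\times\{t\}$, it is a relative effective divisor over $A$, of degree $d_1\le d$ say. It therefore defines a non-constant morphism $u_1:A\to X^{(d_1)}$.

The induced map $A\to\Pic^{d_1}(X)$ is a homomorphism followed by a translation. Hence the divisors $u_1(t)+u_1(-t)$ are all linearly equivalent. There are infinitely many of them, since $u_1$ takes infinitely many values and an effective divisor has only finitely many effective subdivisors. Thus $2d_1\ge\gon(X)>d$. The degrees of the components of $Z$, counted with multiplicity, add up to $d$, and the lemma follows.
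\end{proof}

Removing the components $\{P\}\times A$ decreases $d$ and preserves the hypotheses of Proposition~\ref{prop:key}. So it is enough to prove the proposition when there are none; if there are any, the bound for the smaller degree excludes the case of equality. For the rest of this section we assume that \emph{$Z$ is prime and dominates $X$}.

For $P\in X$, let $Z_P$ be the restriction of $Z$ to $\{P\}\times A$, viewed as an effective divisor on $A$. These divisors are algebraically equivalent to each other. They are also ample. Indeed, $Z_P$ is the pullback under the finite map $u$ of the divisor $P+X^{(d-1)}$ on $X^{(d)}$, and the latter is ample because its pullback to $X^d$ is.

Fix $P_0\in X$, and define divisors on $X\times A$ by
\[
V=\{P_0\}\times A,\qquad H=X\times Z_{P_0},\qquad G=Z-H-dV.
\]
Put
\[
e\;=\;H^b\cdot V\;=\;(Z_{P_0})^b\;>\;0,\qquad s\;=\;-G^2\cdot H^{b-1}.
\]
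Let $Z'$ and $G'$ be the pullbacks of $Z$ and $G$ under $F\times1$. Writing $\equiv$ for numerical equivalence, we have
\begin{equation}\label{eqn:classes}
Z=H+dV+G,\qquad Z'\equiv H+qdV+G'.
\end{equation}

\begin{lem}\label{lem:monomials}
A monomial of degree $b+1$ in $H$, $V$, $G$, $G'$ has intersection number zero unless it is one of
\[
H^bV,\qquad G^2H^{b-1},\qquad GG'H^{b-1},\qquad G'^2H^{b-1}.
\]
\end{lem}
\begin{proof}
The divisor $G$ is numerically equivalent to $Z-H-u(0)\times A$, whose line bundle is trivial on $\{P_0\}\times A$ and on $X\times\{0\}$. This line bundle is therefore the pullback of the Poincar\'e bundle along a morphism $X\to A^\vee$ (see \cite[Section 13]{Mumford}). So the map $\tau=1\times[2]$, which has degree $2^{2b}$ and commutes with $F\times1$, satisfies
\[
\tau^*G\equiv2G,\qquad\tau^*G'\equiv2G',\qquad\tau^*H\equiv4H,\qquad\tau^*V=V.
\]
Consider a monomial with non-zero intersection number, having $i$ factors from $\{G,G'\}$, $j$ factors $H$, and $l$ factors $V$. Pulling back by $\tau$ gives $i+2j=2b$. Also $i+j+l=b+1$. Hence $i=2-2l$, and $(i,j,l)$ is $(2,b-1,0)$ or $(0,b,1)$.
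\end{proof}

\begin{lem}\label{lem:nef}
We have $s\le 2de/b$, with equality if and only if $Z^{b+1}=0$.
\end{lem}
\begin{proof}
The group $A$ acts on $X\times A$ by translation, and the translates of $Z$ are numerically equivalent to $Z$. Since $Z$ contains no fibre $\{P\}\times A$, each point of $X\times A$ is missed by some translate of $Z$. It follows that $Z$ is nef, and so $Z^{b+1}\ge0$ by Kleiman's theorem \cite{Kleiman}. On the other hand, \eqref{eqn:classes} and Lemma~\ref{lem:monomials} give
\[
Z^{b+1}\;=\;(b+1)de-\binom{b+1}{2}s.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:upper}
We have $Z\cdot Z'\cdot H^{b-1}\le(q+1)de+s\sqrt q$.
\end{lem}
\begin{proof}
By \eqref{eqn:classes} and Lemma~\ref{lem:monomials},
\[
Z\cdot Z'\cdot H^{b-1}\;=\;(q+1)de+G\cdot G'\cdot H^{b-1}.
\]
Choose $r\ge1$ so that $rZ_{P_0}$ is very ample. By Bertini's theorem, $b-1$ general members of $\lvert rZ_{P_0}\rvert$ meet in a smooth connected curve $B\subseteq A$; if $b=1$ then $B=A$. The surface $X\times B$ has class $r^{b-1}H^{b-1}$.

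The divisor $G$ has degree $0$ on each $X\times\{t\}$, and is numerically trivial on each $\{P\}\times A$. The same then holds for $G'$. Theorem~\ref{thm:CS} gives
\[
(xG+yG')^2\cdot H^{b-1}\;\le\;0\qquad\text{for all }x,y\in\Z.
\]
The map $F\times1$ has degree $q$ and pulls $H$ back to itself, so $G'^2\cdot H^{b-1}=-qs$. The Cauchy--Schwarz inequality now yields $\lvert G\cdot G'\cdot H^{b-1}\rvert\le s\sqrt q$.
\end{proof}

\begin{lem}\label{lem:lower}
We have $Z\cdot Z'\cdot H^{b-1}\ge n(F)\,e$.
\end{lem}
\begin{proof}
We first check that $Z$ is not contained in $Z'$. If it were, $F$ would map the support of each divisor $u(t)$ into itself. Every $P\in X$ lies in such a support, which has at most $d$ elements. So for every $P$ we would have $F^i(P)=F^j(P)$ for some $0\le i<j\le d$. One pair $(i,j)$ would serve for infinitely many $P$, forcing $F^i=F^j$. This is impossible, as $q^i\ne q^j$.

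Since $Z$ is prime, it follows that the scheme $Z\cap Z'$ has pure dimension $b-1$ and that its cycle represents $Z\cdot Z'$. Let $P$ be a fixed point of $F$. Then $F\times1$ is the identity on $\{P\}\times A$, so $Z$ and $Z'$ cut out the same subscheme $\{P\}\times Z_P$ there. Thus $Z\cap Z'$ contains the pairwise disjoint subschemes $\{P\}\times Z_P$, and the cycle
\[
[Z\cap Z']\;-\sum_{F(P)=P}\bigl[\{P\}\times Z_P\bigr]
\]
is effective. The divisor $H$ is the pullback of an ample divisor, so $H^{b-1}$ is non-negative on this cycle. Finally, $H^{b-1}$ takes the value $e$ on each $\{P\}\times Z_P$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
By Lemmas~\ref{lem:lower}, \ref{lem:upper} and~\ref{lem:nef},
\[
n(F)\,e\;\le\;(q+1)de+s\sqrt q\;\le\;de\left(q+1+\frac{2\sqrt q}{b}\right).
\]
Dividing by $e$ gives the inequality. If $n(F)=d(\sqrt q+1)^2$, then $b=1$ and $s=2de$, so $Z^2=0$ by Lemma~\ref{lem:nef}.
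\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:dim}}\label{sec:proofs}

We now transfer Proposition~\ref{prop:key} to characteristic zero.

\begin{prop}\label{prop:special}
Let $C$ be a curve over a number field $k$ with good reduction at $\mathfrak p$. Let $X$ be its reduction, over an algebraic closure of the residue field, and let $F:X\to X$ have degree $q\ge2$.
\begin{enumerate}[(a)]
\item If $\gon(C)\le d$, then $n(F)\le d(q+1)$.
\item Suppose $W_d(C_{\overline k})$ contains a translate of an abelian subvariety of dimension $b\ge1$. Then $n(F)\le d(q+1+2\sqrt q/b)$. If moreover $n(F)=d(\sqrt q+1)^2$, then $C_{\overline k}$ is a degree $d$ cover of an elliptic curve.
\end{enumerate}
\end{prop}
\begin{proof}
Replacing $k$ by a finite extension, and $\mathfrak p$ by a prime above it, does not change $X$, and we do so freely. Let $R$ be the local ring at $\mathfrak p$, and let $\cC/R$ be the smooth projective model of $C$. An effective divisor on $C$ extends to a relative effective divisor on $\cC$, so $\gon(X)\le\gon(C)$ by semicontinuity of $h^0$. If $\gon(X)\le d$, then Lemma~\ref{lem:pencil} gives $n(F)\le d(q+1)$. This proves (a), and in proving (b) we may assume that
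\[
d\;<\;\gon(X)\;\le\;\gon(C).
\]
The Abel map $\cC^{(d)}\to\Pic^d_{\cC/R}$ is then proper, and each of its geometric fibres is empty or a reduced point. It is therefore a closed immersion.

Let $x+A\subseteq W_d(C)$ be the given translate, with $x$ and $A$ defined over $k$. The Jacobian $J$ of $C$ extends to the abelian scheme $\Pic^0_{\cC/R}$. Hence $A$ also extends to an abelian scheme $\cA/R$, by \cite{SerreTate}. By Poincar\'e's reducibility theorem, there is a homomorphism $J\to A$ whose restriction to $A$ is multiplication by a positive integer. This homomorphism and the inclusion $A\to J$ both extend over $R$, by the N\'eron property. So $\cA\to\Pic^0_{\cC/R}$ has finite kernel on each fibre.

By properness, $x$ extends to an $R$-point of $\Pic^d_{\cC/R}$. Translating by it gives a finite morphism $\cA\to\Pic^d_{\cC/R}$. This factors through the closed subscheme $\cC^{(d)}$, because $\cA$ is reduced and its generic fibre, which is dense, maps into $\cC^{(d)}$. Proposition~\ref{prop:key}, applied to the special fibre of $\cA\to\cC^{(d)}$, gives the inequality in (b).

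Suppose now that $n(F)=d(\sqrt q+1)^2$. Let $\cZ\subset\cC\times_R\cA$ be the relative effective divisor defined by $\cA\to\cC^{(d)}$. It is flat over $R$. By Proposition~\ref{prop:key}, $A$ is an elliptic curve, and the geometric special fibre of $\cZ$ is a prime divisor of self-intersection $0$. The geometric generic fibre $Z$ has the same two properties: intersection numbers are constant in the family, and a decomposition of $Z$ would specialize.

We now work over $\overline k$. Let $S$ be the subgroup of those $t\in A$ with $Z+t=Z$. As $Z$ dominates $C$ and is not all of $C\times A$, the closed subgroup $S$ is proper, hence finite. If $(P,t)$ and $(P,t')$ both lie on $Z$, then the prime divisors $Z$ and $Z+(t'-t)$ meet and have intersection number $0$. They are therefore equal, and $t'-t\in S$. So the image of $Z$ in $C\times A/S$ maps bijectively to $C$. In characteristic zero this makes it the graph of a morphism $C\to A/S$. The fibre of this morphism above the image of a general $t\in A$ is $Z\cap(C\times\{t\})$, which consists of $d$ points.
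\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:main} and~\ref{thm:dim}]
Let $F$ be the $q$-power Frobenius endomorphism of the reduction $X$. It has degree $q$, and $n(F)=\#C(\F_q)$. Theorem~\ref{thm:dim} follows from Lemma~\ref{lem:dichotomy} and Proposition~\ref{prop:special}.

For Theorem~\ref{thm:main}, apply Lemma~\ref{lem:dichotomy} with $a=1$ over the given extension of $k$. Both alternatives in the lemma are properties of $C_{\overline k}$, so Proposition~\ref{prop:special} applies with the same $F$ and gives the inequality. In the case of equality, part (a) of the proposition excludes the first alternative, and part (b) supplies the cover.
\end{proof}

\section{Proofs of Theorems~\ref{thm:modular} and~\ref{thm:exact} and their corollary}\label{sec:modular}

We need the fact that the supersingular points of a modular curve are all fixed by a suitable twist of the $p^2$-power Frobenius. This is due to Ihara (see \cite{Ihara}), and Poonen \cite{Poonen} applies it to gonality. We include the short proof.

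\begin{lem}\label{lem:ss}
Let $M\ge3$, and let $p\nmid M$ be prime. Then $X(M)$ has a model over $\Q(\zeta_M)$ with good reduction above $p$. Its reduction $X/\overline{\F}_p$ has a self-map $F$ of degree $p^2$ with
\[
n(F)\;\ge\;\frac{p-1}{12}\,\mu(\Gamma(M)).
\]
\end{lem}
\begin{proof}
The curve $X(M)$ has a smooth projective model over $\Z[1/M,\zeta_M]$ with geometrically connected fibres \cite[Chapter 10]{KM}. The complement of the cusps is the fine moduli space of triples $(E,P,Q)$, where $P$, $Q$ is a basis of $E[M]$ with Weil pairing $\zeta_M$.

Choose an integer $c$ with $-pc\equiv1\pmod M$. For an elliptic curve $E$ over an $\overline{\F}_p$-scheme, let $\pi:E\to E^{(p^2)}$ be the Frobenius isogeny of degree $p^2$, and put
\[
F(E,P,Q)\;=\;\bigl(E^{(p^2)},\,c\,\pi(P),\,c\,\pi(Q)\bigr).
\]
The new basis has Weil pairing $\zeta_M^{c^2p^2}=\zeta_M$. So $F$ is a self-map of the moduli space, and it extends to $X$. Since $j\circ F=j^{p^2}$, it has degree $p^2$.

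If $E/\overline{\F}_p$ is supersingular, then $[-p]=\lambda\circ\pi$ for an isomorphism $\lambda:E^{(p^2)}\to E$. This isomorphism sends $c\,\pi(P)$ to $P$ and $c\,\pi(Q)$ to $Q$. Hence $F$ fixes every supersingular point. As $M\ge3$, the group $\Aut(E)$ acts freely on the bases of $E[M]$. By the Eichler--Deuring mass formula \cite[Corollary 12.4.6]{KM}, the number of supersingular points on $X$ is
\[
\sum_{E\text{ supersingular}}\frac{\#\SL_2(\Z/M\Z)}{\#\Aut(E)}\;=\;2\mu(\Gamma(M))\cdot\frac{p-1}{24}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modular}]
It is enough to prove \eqref{eqn:moddim}. Indeed, the first inequality of the theorem follows on taking $a=1$ and varying $k$. For $p=2$, $3$, $5$ its constant is $1/108$, $1/96$, $1/108$ respectively, which gives (I) and (II).

Let $d=\delta(C/k)$. Choose a multiple $M\ge3$ of $N$ prime to $p$. The natural map $\phi:X(M)\to X_\Gamma$ has degree $r=\mu(\Gamma(M))/\mu(\Gamma)$. We apply Lemma~\ref{lem:dichotomy} to $C$. If $\gon(C)\le d$, then $\gon(X(M))\le rd$. Otherwise $W_d(C)$ contains a translate of an abelian subvariety of dimension $b\ge a$. Now $\phi^*$ maps $W_d(C)$ into $W_{rd}(X(M))$, and it has finite kernel on Jacobians because $\phi_*\phi^*=[r]$. So $W_{rd}(X(M))$ contains a translate of an abelian subvariety of dimension $b$.

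In both cases, Proposition~\ref{prop:special} and Lemma~\ref{lem:ss} give
\[
\frac{p-1}{12}\,r\mu(\Gamma)\;\le\;rd\left(p^2+1+\frac{2p}{a}\right),
\]
and this is \eqref{eqn:moddim}.
\end{proof}

The matching upper bounds come from two well-known curves of genus $1$.

\begin{lem}\label{lem:genus1}
The curves $X_1(3,9)$ and $X_1(4,8)$ have genus $1$. Their indices are $108$ and $96$ respectively.
\end{lem}
\begin{proof}
The indices are given by the formula for $\mu(m,N)$. Let $(m,N)$ be $(3,9)$ or $(4,8)$, and put $\ell=N/m$. Then $X_1(m,N)$ is the quotient of $X(N)$ by the automorphism $z\mapsto z+m$, which has prime order $\ell$. As $\Gamma(m)$ acts freely on the upper half-plane, the fixed points of this automorphism are cusps.

The cusps of $X(N)$ are the classes $\pm(x,y)$ of vectors of order $N$ in $(\Z/N\Z)^2$, and the automorphism sends $(x,y)$ to $(x+my,y)$. A cusp is fixed precisely when $\ell\mid y$. This gives $9$ fixed cusps for $N=9$, and $8$ for $N=8$. The curves $X(9)$ and $X(8)$ have genera $10$ and $5$. If $g$ is the genus of the quotient, the Riemann--Hurwitz formula reads
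\[
18=3(2g-2)+2\cdot9\qquad\text{and}\qquad 8=2(2g-2)+8
\]
in the two cases. So $g=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
The lower bounds are parts (I) and (II) of Theorem~\ref{thm:modular}.

For the upper bounds, let $(m_0,N_0)=(3,9)$ in case (a), and $(m_0,N_0)=(4,8)$ in case (b). Put $w=m_0/\gcd(m,m_0)$. The hypotheses imply that $m_0\mid wm$ and $wN_0\mid N$. Conjugation by $\left(\begin{smallmatrix}w&0\\0&1\end{smallmatrix}\right)$ multiplies the upper right entry of a matrix by $w$ and divides the lower left entry by $w$. It therefore carries $\Gamma_1(m,N)$ into $\Gamma_1(m_0,N_0)$. Conjugation preserves covolume, so $z\mapsto wz$ induces a morphism
\[
X_1(m,N)\longrightarrow X_1(m_0,N_0)
\]
of degree $d=\mu(m,N)/\mu(m_0,N_0)$. By Lemma~\ref{lem:genus1} the target has genus $1$. Choose a number field $k$ over which the morphism is defined and the target has infinitely many rational points. Their preimages have degree at most $d$ over $k$, so $\bdelta(X_1(m,N))\le d$.
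\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torsion}]
Part (iii) is trivial for $N\le3$, so suppose $N\ge4$. Pairs consisting of an elliptic curve and an embedding of $G$ in it have a fine moduli space over $\Q$. Each geometric component of this space is isomorphic to the complement of the cusps in $X_1(m,N)$, and the $j$-map has finite fibres. Hence $G$ potentially occurs infinitely often in degree $d$ if and only if $d\ge\bdelta(X_1(m,N))$.

A $2$-group of order at least $32$ satisfies the hypotheses of Theorem~\ref{thm:exact}(b), and has $\mu(m,N)=3mN^2/8$. A $3$-group of order at least $27$ satisfies those of Theorem~\ref{thm:exact}(a), and has $\mu(m,N)=4mN^2/9$. This proves (i) and (ii). For a prime $N\ge5$ we have $\mu(1,N)=(N^2-1)/2$, and (iii) follows from Theorem~\ref{thm:modular}(II).
\end{proof}

\subsection{A remark on the level}
Our method needs a small prime of good reduction, and we have not proved that $\bdelta(X_\Gamma)\ge\mu(\Gamma)/108$ when the level is divisible by $30$. The primes $p=7$, $11$, $13$ in Theorem~\ref{thm:modular} give the denominators $128$, $172.8$, $196$. So Theorem~\ref{thm:modular} improves on Theorem~\ref{thm:old} exactly when the level is not divisible by $30030=2\cdot3\cdot5\cdot7\cdot11\cdot13$.

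\section{Points of small degree on some $X_1(N)$}\label{sec:examples}

The second alternative of Lemma~\ref{lem:dichotomy} cannot be ignored for $X_1(N)$, even over $\Q$.

\begin{example}
The quotient $X_0^+(131)$ is an elliptic curve of positive rank over $\Q$ (see \cite{Bars}), and $X_1(131)$ covers it with degree $130$. Thus $\delta(X_1(131)/\Q)\le130$. The index is $8580$. The pencil case of the proof of Theorem~\ref{thm:modular}, with $p=2$, shows that the gonality is at least $8580/60=143$. So these points do not come from a map to $\PP^1$. Theorem~\ref{thm:modular} gives $\bdelta(X_1(131))\ge90$, whereas Theorem~\ref{thm:old} gives $43$.
\end{example}

A point on a curve $C/\Q$ is \textbf{sporadic} if its degree is less than $\delta(C/\Q)$. Clark, Genao, Pollack and Saia \cite{CGPS} find sporadic CM points on modular curves by comparing their degrees with lower bounds such as Theorem~\ref{thm:old}. Theorem~\ref{thm:modular} extends the range of this comparison.

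\begin{cor}\label{cor:sporadic}
Let $N$ be prime. Then $X_1(N)$ has a sporadic point with $j=0$ if $N\equiv1\pmod 3$ and $N\ge67$. It has a sporadic point with $j=1728$ if $N\equiv1\pmod4$ and $N\ge97$.
\end{cor}
\begin{proof}
Let $E$ have complex multiplication by the ring of integers of $K=\Q(\sqrt{-3})$ in the first case, and of $K=\Q(i)$ in the second. Let $w$ be the number of roots of unity in $K$. The prime $N$ splits in $K$, and the kernel of a prime above it gives a $K$-point of $X_0(N)$. There are $(N-1)/w$ geometric points of $X_1(N)$ above this point. So each has degree at most $2(N-1)/w$ over $\Q$. This is less than $(N^2-1)/192$ once $N+1>384/w$, and we apply Theorem~\ref{thm:modular}(II).
\end{proof}

The same argument with Theorem~\ref{thm:old} requires $N>133$ and $N>200$ respectively. Table~\ref{tab:X1} compares the two bounds for the first few primes in Corollary~\ref{cor:sporadic}.

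\begin{table}[ht]
\begin{tabular}{|c|c|c|c|c|}
\hline
$N$ & $\mu(1,N)$ & Theorem~\ref{thm:old} & Theorem~\ref{thm:modular} & CM point\\
\hline\hline
67 & 2244 & 12 & 24 & 22\\
73 & 2664 & 14 & 28 & 24\\
79 & 3120 & 16 & 33 & 26\\
97 & 4704 & 24 & 49 & 32\\
101 & 5100 & 26 & 54 & 50\\
103 & 5304 & 27 & 56 & 34\\
109 & 5940 & 30 & 62 & 36\\
113 & 6384 & 32 & 67 & 56\\
127 & 8064 & 40 & 84 & 42\\
\hline
\end{tabular}
\medskip
\caption{The third and fourth columns are lower bounds for $\bdelta(X_1(N))$. The last column is the upper bound $2(N-1)/w$ for the degree of the CM point in Corollary~\ref{cor:sporadic}, with $w=6$ whenever $N\equiv1\pmod3$.}
\label{tab:X1}
\end{table}

\end{document}
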